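\documentclass[10pt,a4paper]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem*{Definition}{Definition}

\def\reg{\operatorname{reg}}
\def\Reg{\operatorname{Reg}}
\def\ed{\operatorname{end}}
\def\indeg{\operatorname{indeg}}
\def\hdeg{\operatorname{hdeg}}
\def\gen{\operatorname{gen}}
\def\Ext{\operatorname{Ext}}
\def\Tor{\operatorname{Tor}}
\def\Hom{\operatorname{Hom}}
\def\coker{\operatorname{coker}}
\def\rank{\operatorname{rank}}
\def\ord{\operatorname{ord}}
\def\ia{{\mathfrak a}}
\def\ig{{\mathfrak g}}
\def\ol{\overline}

\begin{document}
\title[The optimal exponent for Castelnuovo-Mumford regularity]{The optimal exponent in the doubly exponential bound for Castelnuovo-Mumford regularity}
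\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Over any field of positive characteristic, the largest Castelnuovo-Mumford regularity of an ideal generated in degree at most $d$ in $n$ variables is shown to have order exactly $d^{F_{n-1}}$ for each $n\geq 2$, where $F_j$ is the $j$-th Fibonacci number. The upper bound holds over every field, so $F_{n-1}$ is the best possible characteristic-free exponent. We also obtain the optimal exponent in the general estimate for the regularity of Ext modules, and a lower bound for the degree of any polynomial that bounds the homological degree in terms of the regularity.
\end{abstract}

\section{Introduction}

Let $R$ be a polynomial ring in $n\geq 2$ variables over a field $k$. Write $\Reg_k(n,d)$ for the largest Castelnuovo-Mumford regularity of a homogeneous ideal of $R$ generated in degrees at most $d$. For fixed $n$ this number is bounded by a power of $d$, and the problem treated here is to find that power.

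Let $F_0=0$, $F_1=1$ and $F_{j+2}=F_j+F_{j+1}$ be the Fibonacci numbers. Our main result is that, if $k$ has characteristic $p>0$, then
$$
\gamma\, d^{F_{n-1}}\ \leq\ \Reg_k(n,d)\ \leq\ (4d)^{F_{n-1}}\qquad\text{for all } d\geq 1,
$$
where $\gamma>0$ depends only on $n$ and $p$. So the exponents for $n=4,5,6,7,\ldots$ are $2,3,5,8,\ldots$, and the base of the doubly exponential growth is the golden ratio. The lower bound is the heart of the paper. It is attained by the first syzygies of ideals whose number of generators does not grow with $d$. The upper bound is valid over every field. We do not know whether it is also sharp in characteristic zero.

The problem goes back to the bounds of Hermann \cite{He} for linear equations over a polynomial ring. The estimate $\Reg_k(n,d)\leq (2d)^{2^{n-2}}$ follows in characteristic zero from work of Galligo \cite{Ga} and Giusti \cite{Gi}, and was proved in every characteristic by Caviglia and Sbarra \cite{CS}. It was extended to modules and refined in \cite{CFN} and \cite{CD}, with exponents that remain of order $2^n$. In the other direction, the ideals of Mayr and Meyer \cite{MM} have doubly exponential regularity, as shown by Bayer and Stillman \cite{BS}. The best published lower bound that we know for large $n$ comes from the construction of Yap \cite{Ya}, whose exponent is about $2^{n/2}$. For $n=4$, quadratic growth was exhibited by Caviglia \cite{Ca}. We refer to Bayer and Mumford \cite{BM} for a discussion of the expectation that the worst case is roughly $d^{2^n}$.

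Chardin, Ha and Hoa \cite{CHH} used the bound of \cite{CFN} to estimate the regularity of $\Ext^i_R(M,N)$, and their estimate inherits the exponent $2^{n-2}$. In Theorem \ref{ext} this is replaced by $F_{n-1}$, which is optimal. They also answered a question of Vasconcelos \cite[page 261]{Va} by bounding the homological degree by a polynomial in the regularity. Theorem \ref{hdeg} shows that for algebras of dimension $n$, in positive characteristic, such a polynomial must have degree at least $F_{n-1}$.

As in \cite{MM} and \cite{Ya}, our examples come from nested linear systems of small degree that simulate multiplication by huge powers of the variables. Yap's construction spends two variables to square the exponent. Ours spends one variable to pass from $d^{F_{i+1}}$ to $d^{F_{i+2}}$. The new device is a singular hypersurface with several branches along a linear subspace. On each branch the Frobenius map computes the $q$-th power of one prescribed element. These computations are valid on different thickened branches, but the hypersurface is arranged so that all of them contain a common subscheme of thickness proportional to $q$ in two directions. This leaves enough room to repeat the construction.

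The upper bound is proved in Section \ref{A}. Section \ref{B} is devoted to the hypersurface just mentioned, and Section \ref{C} to the construction of the extremal ideals. Ext modules and the homological degree are treated in the last Section \ref{D}.

\section{A general estimate on the regularity of modules}\label{A}

In this section the characteristic is arbitrary. We eliminate the variables one at a time, as Hermann does, but we follow the relations of a module over smaller and smaller polynomial subrings. Over such a subring the module need not be finitely generated.

\begin{Definition}
Let $S$ be a standard graded polynomial ring over $k$, and let $\lambda,t$ be positive integers. A graded $S$-module $M$ is of \emph{type $(\lambda,t)$ over $S$} if there is an exact sequence of graded $S$-modules
$$0\to K\to P\to M\to 0,$$
where $P$ is free, possibly of infinite rank, with a basis in nonnegative degrees, and $K$ has rank at most $\lambda$ and is generated by finitely many elements of degrees at most $t$.
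\end{Definition}

The point of the next lemma is that eliminating two variables costs essentially no more in degree than eliminating one. Its proof uses the factorization of minors of Buchsbaum and Eisenbud \cite{BE}; compare also Lazard's bounds in few variables \cite{La}.

\begin{Lemma}\label{elim}
Assume that $k$ is infinite, $\dim S\geq 2$, and $M$ is of type $(\lambda,t)$ over $S$. Let $S'\subset S$ be the subring generated by a general hyperplane of $S_1$. Then:

{\rm (1)} $\Tor_1^{S'}(M,k)$ vanishes in degrees greater than $2\lambda t$.

{\rm (2)} If $\Tor_1^{S'}(M,k)$ vanishes in degrees greater than $t'\geq 1$, then $M$ is of type $(\lambda t,t')$ over $S'$.

{\rm (3)} For each such $S'$, if $S''\subset S'$ is generated by a general hyperplane of $S'_1$, then $\Tor_1^{S''}(M,k)$ vanishes in degrees greater than $4\lambda t$.
\end{Lemma}

\begin{proof}
Set $\rho:=\rank K\leq\lambda$. If $\rho=0$, then $M$ is free and there is nothing to prove. Otherwise let $v_1,\ldots,v_\nu$ be nonzero homogeneous generators of $K$, of degrees $a_1,\ldots,a_\nu\leq t$. The products of $\rho$ elements of $K$ in $\bigwedge^\rho P$ are proportional over the fraction field. As $S$ is factorial, we can write
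$$w_1\wedge\cdots\wedge w_\rho=g(w_1,\ldots,w_\rho)\,\eta\qquad(w_i\in K),$$
where $\eta\in\bigwedge^\rho P$ is homogeneous and the values of $g:K^\rho\to S$ have no common factor. These values generate an ideal $\ig$ that is the unit ideal or has height at least two. It is generated by the forms $g_J:=g(v_{j_1},\ldots,v_{j_\rho})$, which have degrees at most $\lambda t$. When $g_J\neq0$, Cramer's rule gives
\begin{equation}\label{cramer}
g_J\,v\in Sv_{j_1}+\cdots+Sv_{j_\rho}\qquad\text{for all } v\in K.
\end{equation}

The condition we impose on $S'$ is that some $g_J\eta$ be nonzero modulo $S'_+$. Let $S^*$ be either $S'$ or $S''$, and let a bar denote tensor product with $\ol S:=S/S^*_+S$. Then
$$H:=\Tor_1^{S^*}(M,k)=\ker(\ol K\to\ol P),$$
and the image $L$ of $\ol K$ in $\ol P$ has rank $\rho$. If $\ol g_J\neq0$, the images of $v_{j_1},\ldots,v_{j_\rho}$ in $\ol P$ are linearly independent, because their product is $\ol g_J\ol\eta\neq0$. Together with (\ref{cramer}), this shows that
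\begin{equation}\label{kill}
\ig H=0.
\end{equation}

(1) Take $S^*=S'$, so that $\ol S=k[x]$. As $L$ is free, $H$ is a direct summand of $\ol K$, and is generated in degrees at most $t$. By (\ref{kill}) it is killed by $x^{\lambda t}$. The assertion follows.

(2) Keep $S^*=S'$. By the theory of elementary divisors, $P$ has a homogeneous basis containing elements $e_1,\ldots,e_\rho$ such that $L=\bigoplus_i k[x]\,x^{c_i}\ol e_i$ with $c_i\leq t$. Let $P_0$ be spanned by the other basis elements. The map $K\to P/P_0$ has rank $\rho$, so it is injective, and hence $P_0$ embeds in $M$. Let $Q$ be the free $S'$-module on the elements $x^ae_i$ with $0\leq a<c_i$. Then $Q\oplus P_0\to M$ is a minimal free cover over $S'$. Its kernel $K'$ meets $P_0$ trivially, so $\rank K'\leq\rank Q\leq\lambda t$. Finally $K'/S'_+K'\cong H$ is finite dimensional and vanishes in degrees greater than $t'$.

(3) Write $S=S'[x]$. The ideal $\ig$ contains a form that is monic in $x$. So $S/\ig$ is finite over $S'$, of dimension less than $\dim S'$, and $\ig\cap S'$ contains a nonzero form. Choose $S''$ such that this form is nonzero modulo $S''_+$, and take $S^*=S''$. Now $\ol S=k[x,y]$, and $\ig\ol S$ has finite colength and is generated in degrees at most $\lambda t$. It therefore contains two coprime forms of degree $\lambda t$, and hence all forms of degree $2\lambda t-1$.

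It remains to bound the degrees of the generators of $H$. This module is a quotient of the first term of a free resolution
$$0\to\bigoplus_{i=1}^{\nu-\rho}\ol S(-b_i)\to\bigoplus_{j=1}^{\nu}\ol S(-a_j)\to L\to0 .$$
For large $u$ we have $\dim_kL_u=\rho(u+1)-\sum a_j+\sum b_i$. As $L$ embeds in a free module of rank $\rho$ generated in nonnegative degrees, we get $\sum b_i\leq\sum a_j$. A nonzero maximal minor of the first map provides an injection $i\mapsto j(i)$ with $b_i\geq a_{j(i)}$. Then $\sum_i(b_i-a_{j(i)})$ is at most the sum of the $\rho$ remaining $a_j$, hence at most $\lambda t$. Thus $b_i\leq t+\lambda t$ for all $i$. By (\ref{kill}), $H$ vanishes in degrees at least $t+3\lambda t-1$.
\end{proof}

\begin{Theorem}\label{upper}
Let $R$ be a polynomial ring in $n\geq2$ variables over any field. Let $M$ be a finitely generated graded $R$-module of type $(\lambda,t)$, generated in degrees at most $t$. Then
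$$\reg(M)<(4\lambda t)^{F_{n-1}}.$$
\end{Theorem}

\begin{proof}
We may assume that $k$ is infinite. Set $\mu:=4\lambda t$, $(\lambda_0,t_0):=(\lambda,t)$ and
$$\lambda_j:=\tfrac14\mu^{F_{j+1}},\qquad t_j:=\mu^{F_j}\qquad(j\geq1).$$
Then $t_1\geq2\lambda_0t_0$, and $\lambda_{j+1}=\lambda_jt_j$ and $t_{j+2}=4\lambda_jt_j$ for all $j\geq0$.

We choose subrings $R=S^0\supset S^1\supset\cdots\supset S^{n-1}=k[l]$, each generated by a general hyperplane in the linear forms of the previous one, such that $M$ is of type $(\lambda_j,t_j)$ over $S^j$. For $j=1$ this is possible by Lemma \ref{elim} (1) and (2). For $j\geq2$, part (3) applied to $S^{j-2}\supset S^{j-1}\supset S^j$ shows that $\Tor_1^{S^j}(M,k)$ vanishes in degrees greater than $t_j$, and part (2) applied to $S^{j-1}\supset S^j$ gives the required type.

In particular $(0:_Ml)(-1)=\Tor_1^{k[l]}(M,k)$ vanishes in degrees greater than $\mu^{F_{n-1}}$. So $l$ is filter regular on $M$, and by \cite[Proposition 1.2]{CH},
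$$\reg(M)=\max\{\ed(0:_Ml),\ \reg(M/lM)\},$$
where $\ed$ denotes the largest degree of a nonzero component. The module $M/lM$ satisfies the same hypotheses over $R/lR$. We conclude by induction on $n$, noting that in one variable the regularity is at most $t<\mu$.
\end{proof}

A proper homogeneous ideal $I$ generated in degrees at most $d$ gives a module $R/I$ of type $(1,d)$. Hence:

\begin{Corollary}\label{upperideal}
For every field $k$ and all $n\geq2$, one has $\Reg_k(n,d)\leq(4d)^{F_{n-1}}$.
\end{Corollary}

\section{A hypersurface with many branches}\label{B}

Fix an integer $m\geq2$ and set
$$\kappa:=2m^2,\qquad b:=2\kappa-1.$$
Note that $b$ is prime to $m$. Let $C$ be a polynomial ring over $k$, let $w$ be one of its variables, and let $\ell:=w^D$ with $D\geq1$. Let $f_1,\ldots,f_m$ be arbitrary elements of $C$. In $C[x,y]$ we define
$$x_j:=x-y^j,\qquad P_j:=\prod_{i\neq j}x_i,\qquad \alpha_j:=x_jP_j^2,\qquad\beta_j:=y^\kappa P_j^2\qquad(1\leq j\leq m),$$
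and
\begin{equation}\label{defE}
G:=x_1\cdots x_m-y^\kappa\sum_{j=1}^mf_jP_j,\qquad E:=y^b-\ell\,G,\qquad B:=C[x,y]/(E).
\end{equation}
It is essential that $\alpha_j$ and $\beta_j$ involve only $x$ and $y$. Since $\deg_yG\leq\kappa+m(m+1)/2<b$, the polynomial $E$ is monic of degree $b$ in $y$. So $B$ is free over $C[x]$, with basis $1,y,\ldots,y^{b-1}$.

\begin{Lemma}\label{ident}
In $B$ one has $y^b=\ell G$, $\ x^{mb}\in GB$, and $\alpha_j-f_j\beta_j\in GB$ for all $j$.
\end{Lemma}

\begin{proof}
The first equality holds by definition, and shows that $y^b\in GB$. As $G\equiv x^m$ modulo $y$, we have $x^{mb}\in(G,y^b)$. Modulo $y^{2\kappa}$ we have $G\equiv\prod_i(x_i-f_iy^\kappa)$ and $x_i^2\equiv(x_i-f_iy^\kappa)(x_i+f_iy^\kappa)$. Therefore
$$\alpha_j-f_j\beta_j=(x_j-f_jy^\kappa)\prod_{i\neq j}x_i^2\equiv G\prod_{i\neq j}(x_i+f_iy^\kappa)\pmod{y^{2\kappa}},$$
and $2\kappa>b$.
\end{proof}

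In characteristic $p$, with $q$ a power of $p$, the congruence $\alpha_j^qu\equiv\beta_j^qv$ modulo $G^q$ is thus solved by $v=f_j^qu$. The next result says that it determines $v$ modulo a deep ideal, the same for all $j$. It is an explicit instance of Izumi's comparison of valuations \cite{Iz}, and is close in spirit to the valuative and colon criteria for tight closure in \cite{HH} and \cite{Ab}. We give a direct proof.

\begin{Proposition}\label{colon}
Let $s\geq1$ and $q\geq4mb^2s$. Then, for every $j$,
$$G^qB:_B\beta_j^q\ \subseteq\ (x^s,\ell^s)B.$$
In particular $G^q\in(x^s,\ell^s)B$.
\end{Proposition}

\begin{proof}
Let $v\neq0$ be an element of $B$ with $\beta_j^qv\in G^qB$. Let $N(v)\in C[x]$ be the determinant of multiplication by $v$ on $B$. By the Cayley-Hamilton theorem, $N(v)\in vB$.

We first restrict to the $j$-th branch. Let $L$ be the fraction field of $C$, and view $E$ as a polynomial in $x$ over $L[[y]]$. At $x=y^j$, the polynomial $P_j$ has order
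$$e:=\sum_{i\neq j}\min\{i,j\}\leq m(m-1)/2$$
in $y$. At the same point $\partial E/\partial x$ has order $e$, and $E$ has order at least $\kappa>2e$. By Hensel's lemma, $E$ has a root $\xi\in L[[y]]$ with $\ord(\xi-y^j)\geq\kappa-e>m$. Under the homomorphism $B\to L[[y]]$ sending $x$ to $\xi$, we have
$$\ord x=j,\qquad\ord\beta_j=\kappa+2e\leq b-1,\qquad\ord G=\ord(y^b/\ell)=b.$$
Hence $v$, and with it $N(v)$, has order at least $q$. As $N(v)\in C[x]$, it follows that
\begin{equation}\label{norm}
\text{every monomial of $N(v)$ has degree at least $q/m$ in $x$.}
\end{equation}

Now give $x,y,w$ the weights $1$, $2$, $(2b-m)/D$, and give the other variables of $C$ weight $0$. The part of $E$ of lowest weight is $E_0:=y^b-\ell x^m$. Since $b$ is prime to $m$ and $x$ does not divide $\ell$, this polynomial is irreducible. So $B_0:=C[x,y]/(E_0)$ is a domain.

Represent $v$ by a polynomial of degree less than $b$ in $y$. Let $v_0$ be its part of lowest weight, and let $\sigma$ be this weight. In the matrix of multiplication by $v$ on $B$, the coefficient of $y^a$ in $vy^i$ has no term of weight less than $\sigma+2i-2a$. Its part of that weight is the corresponding entry of the matrix of $v_0$ on $B_0$. The part of weight $b\sigma$ of $N(v)$ is therefore the determinant of $v_0$ on $B_0$, which is nonzero. By (\ref{norm}), we get
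$$\sigma\geq q/(mb)\geq4bs.$$
On the other hand, a monomial that is divisible by none of $x^s$, $\ell^s$, $y^b$ has weight less than $s+(2b-m)s+2b\leq4bs$. So every monomial of $v$ is divisible by $x^s$ or by $\ell^s$.
\end{proof}

\section{Ideals of extremal regularity}\label{C}

From now on $k$ has characteristic $p>0$, unless stated otherwise.

\begin{Theorem}\label{lower}
Let $n\geq2$. There is a constant $\gamma>0$, depending only on $n$ and $p$, such that for every $d\geq1$ some ideal $I\subset R$ generated by forms of degree $d$ satisfies
$$\reg(I)\geq\gamma\,d^{F_{n-1}}.$$
One can take the number of generators of $I$ to be bounded in terms of $n$ and $p$. For $n\geq4$ and large $d$, one can also require that $I$ have a minimal first syzygy of degree at least $\gamma\,d^{F_{n-1}}$.
\end{Theorem}

For $n\leq3$ we have $F_{n-1}=1$, and a principal ideal will do. The case $n\geq4$ needs some preparation. Set
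$$m:=n-1\geq3,\qquad A:=k[z_1,\ldots,z_m],$$
and let $b$ be as in Section \ref{B}. The polynomials considered below need not be homogeneous.

All our objects depend on a parameter $\delta$, which runs through the sufficiently large powers of $p$. The word ``bounded'' and the symbol $O(\ )$ refer to constants independent of $\delta$. These depend only on $m$, $p$ and, when it is present, an auxiliary constant $c$. We put
$$\delta_h:=\delta^{F_h},\qquad\text{so that}\qquad\delta_0=1,\quad\delta_1=\delta_2=\delta,\quad\delta_h\delta_{h+1}=\delta_{h+2}.$$

Let $\ia:=(z_1^{c_0\delta},z_2^{c_0\delta})$ for some constant $c_0$, and $\ol A:=A/\ia$. A submodule of $\ol A^{\,r}$ is called \emph{definable} if it is the projection to $r$ coordinates of the kernel, over $\ol A$, of a matrix of bounded size whose entries are polynomials of degree $O(\delta)$. This is the notion of a positive primitive formula from the model theory of modules \cite{Pr}, with a control on its size. Products, intersections and coordinate projections of a bounded number of definable modules are definable.

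\begin{Definition}
Let $J$ be a proper ideal of $A$. A \emph{model} of $A/J$ consists of a definable ideal $\Delta\subseteq\ol A$, an element $\omega\in\Delta$, and an $A$-linear map $\pi:\Delta\to A/J$ with $\pi(\omega)=1$. A polynomial $g\in A$ is \emph{available} in the model if there is a definable module $\Gamma_g\subseteq\Delta^2$ such that
$$(\omega,g\omega)\in\Gamma_g,\qquad\text{and}\qquad\pi(v)=g\,\pi(u)\ \text{ for all }(u,v)\in\Gamma_g.$$
\end{Definition}

No condition of size is imposed on $\omega$, $\pi$, $J$ or $g$.

\begin{Lemma}\label{transfer}
Fix a model $(\Delta,\omega,\pi)$ of $A/J$.

{\rm (1)} Polynomials of degree $O(\delta)$ are available. So is any polynomial expression of bounded degree in a bounded number of available elements.

{\rm (2)} Let $\Sigma$ be a system of bounded size of homogeneous linear equations in $r$ unknowns, with available coefficients. There is a definable module $\Sigma^\sharp\subseteq\Delta^r$ with the following properties: if $u\in A^r$ solves $\Sigma$, then $u\omega\in\Sigma^\sharp$; and if $u\in\Sigma^\sharp$, then $\pi(u)$ solves $\Sigma$ in $A/J$.
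\end{Lemma}

\begin{proof}
(1) If $\deg g=O(\delta)$, take the graph of multiplication by $g$ on $\Delta$. If $g$ and $g'$ are available, take for $\Gamma_{g+g'}$ the pairs $(u,v+v')$ with $(u,v)\in\Gamma_g$ and $(u,v')\in\Gamma_{g'}$. Take for $\Gamma_{gg'}$ the pairs $(u,v')$ such that $(u,v)\in\Gamma_g$ and $(v,v')\in\Gamma_{g'}$ for some $v$.

(2) Replace each equation $\sum_ag_au_a=0$ by the condition that there exist elements $v_a$ with $(u_a,v_a)\in\Gamma_{g_a}$ and $\sum_av_a=0$. Both properties follow from the definition.
\end{proof}

The ideals for which we build models have the form
\begin{equation}\label{defJ}
J=(E_1,\ldots,E_{i-1},\ z_i^{c\delta_i},\ z_{i+1}^{c\delta_{i+1}}),\qquad1\leq i\leq m-2,
\end{equation}
where $E_h\in(z_h,z_{h+1})\,k[z_h,\ldots,z_m]$ is monic of degree $b$ in $z_h$. The ring
$$A^\flat:=A/(E_1,\ldots,E_{i-1})$$
is free over $k[z_i,\ldots,z_m]$, with a basis formed by the monomials in $z_1,\ldots,z_{i-1}$ whose exponents are less than $b$. So each element of $A/J$ has a unique representative with degree less than $b$ in $z_1,\ldots,z_{i-1}$, less than $c\delta_i$ in $z_i$, and less than $c\delta_{i+1}$ in $z_{i+1}$. We call it the \emph{normal form} of the element, and write $\deg_m$ for its degree in $z_m$.

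\begin{Proposition}\label{models}
Let $1\leq i\leq m-2$ and let $c$ be a power of $p$. For a suitable constant $c_0$, there are an ideal $J$ of the form {\rm (\ref{defJ})} and a model $(\Delta,\omega,\pi)$ of $A/J$ such that:

{\rm (a)} $z_j^{\delta_h/c}$ is available whenever $1\leq h\leq j\leq m$ and $h\leq i+1$;

{\rm (b)} if $u\in\Delta$ is the class of a polynomial of degree at most $e$, then $\deg_m\pi(u)\leq e+O(\delta_{i+1})$.
\end{Proposition}

\begin{proof}
We use induction on $i$. For $i=1$, take $c_0=c$, $J=\ia$, $\Delta=\ol A$, $\omega=1$ and $\pi$ the identity.

Let $i\leq m-3$. We prove the statement for $i+1$ and a given $c$. Let $r$ be the least power of $p$ with $r\geq4mb^2$, and let $J$ and $(\Delta,\omega,\pi)$ be given by the induction hypothesis for $i$ and the constant $c^*:=r^2c^2$. We keep the same ring $\ol A$. Set
$$s:=c\,\delta_i,\qquad q:=rs,\qquad t:=mbq.$$
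Then $q$ is a power of $p$. We apply Section \ref{B} with $C:=k[z_{i+2},\ldots,z_m]$ and
$$y:=z_i,\qquad x:=z_{i+1}^{\delta_{i-1}},\qquad\ell:=z_{i+2}^{\delta_{i+1}},\qquad
f_j:=\begin{cases}z_j^{\delta_{i+1}/c^*}&\text{if }j\geq i+2,\\0&\text{otherwise.}\end{cases}$$
Let $E_i$ be the polynomial $E$ of (\ref{defE}), and put
$$J':=(E_1,\ldots,E_i,\ x^s,\ \ell^s).$$
As $x^s=z_{i+1}^{c\delta_{i+1}}$ and $\ell^s=z_{i+2}^{c\delta_{i+2}}$, this ideal has the form (\ref{defJ}) for $i+1$ and $c$.

By (a) and Lemma \ref{transfer} (1), the elements $x$, $y$, $\ell$, $f_j$ are available in the given model, and so are $y^q=z_i^{rc\delta_i}$ and $x^q=z_{i+1}^{rc\delta_{i+1}}$. Hence so are
$$E,\qquad x^t,\qquad y^{bq},\qquad\alpha_j^q=\alpha_j(x^q,y^q),\qquad\beta_j^q=\beta_j(x^q,y^q).$$

The ring $A^\flat$ is free over $C[x,y]$. So $B^\flat:=A^\flat/(E)$ is free over $B$, and Lemma \ref{ident} and Proposition \ref{colon} remain true in $B^\flat$. Also $B^\flat$ is free over $k[x,\ell]$. The ideal $JB^\flat$ is generated by $y^{rcq}$ and $x^{rcq}$, so it is contained in $(y^{bq},x^{2t})$. In particular
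$$\widetilde B:=B^\flat/(y^{bq},x^t)$$
is a quotient of $A/J$. In $B^\flat$ we have $y^{bq}=\ell^qG^q$ and $x^t\in(G^q)$, and $\ell$ is a nonzerodivisor modulo $x^t$. Therefore $(y^{bq},x^t):\ell^q=(G^q,x^t)=(G^q)$. Multiplication by $\ell^q$ thus induces an isomorphism
\begin{equation}\label{iso}
B^\flat/(G^q)\ \cong\ \ell^q\widetilde B.
\end{equation}

\smallskip
\emph{The new model.} Consider the equation
$$\Sigma_0:\qquad x^tu=E\,a_1+y^{bq}a_2$$
in the unknowns $u,a_1,a_2$. Let $\Delta'\subseteq\Delta$ be the projection of $\Sigma_0^\sharp$ to the coordinate $u$. In $B$ we have $x^t\ell^q\in(\ell^qG^q)=(y^{bq})$, so $\Sigma_0$ has a solution over $A$ with $u=\ell^q$. Hence $\omega':=\ell^q\omega$ belongs to $\Delta'$.

Let $u\in\Delta'$, and let $\hat u\in A$ represent $\pi(u)$. In $B^\flat$ we get
$$x^t\hat u\in(y^{bq},x^{2t})\subseteq(\ell^q,x^{2t}),$$
and hence
\begin{equation}\label{div}
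\hat u\in(\ell^q,x^t)B^\flat.
\end{equation}
So the image of $\pi(u)$ in $\widetilde B$ lies in $\ell^q\widetilde B$. Dividing by $\ell^q$ by means of (\ref{iso}), we obtain an $A$-linear map
$$\theta:\Delta'\to B^\flat/(G^q)\qquad\text{with}\qquad\theta(\omega')=1.$$
By Proposition \ref{colon}, $A/J'=B^\flat/(x^s,\ell^s)$ is a quotient of $B^\flat/(G^q)$. Let $\pi':\Delta'\to A/J'$ be the map induced by $\theta$. Then $(\Delta',\omega',\pi')$ is a model of $A/J'$.

\smallskip
\emph{Proof of {\rm (a)}.} An element $g$ that is available in the old model remains so in the new one, by means of $\Gamma_g\cap(\Delta')^2$. As $c$ divides $c^*$, this settles the cases $h\leq i+1$.

Let $j\geq i+2$, and consider the equation
$$\Sigma_j:\qquad\alpha_j^q\,u-\beta_j^q\,v=E\,a_1+y^{bq}a_2.$$
Let $\Gamma$ be the intersection of $(\Delta')^2$ with the projection of $\Sigma_j^\sharp$ to the coordinates $(u,v)$. By Lemma \ref{ident},
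\begin{equation}\label{frob}
\alpha_j^q-f_j^q\beta_j^q=(\alpha_j-f_j\beta_j)^q\in G^qB.
\end{equation}
As $\ell^qG^q=y^{bq}$ in $B$, the equation $\Sigma_j$ has a solution over $A$ with $(u,v)=(\ell^q,f_j^q\ell^q)$. Thus $(\omega',f_j^q\omega')\in\Gamma$.

Conversely, let $(u,v)\in\Gamma$. Then $\alpha_j^q\pi(u)=\beta_j^q\pi(v)$ in $\widetilde B$, so $\alpha_j^q\theta(u)=\beta_j^q\theta(v)$. By (\ref{frob}),
$$\beta_j^q\,\bigl(\theta(v)-f_j^q\theta(u)\bigr)=0\qquad\text{in }B^\flat/(G^q).$$
Proposition \ref{colon} now gives $\pi'(v)=f_j^q\pi'(u)$. So $f_j^q=z_j^{\delta_{i+2}/(rc)}$ is available in the new model, and so is its $r$-th power $z_j^{\delta_{i+2}/c}$.

\smallskip
\emph{Proof of {\rm (b)}.} Let $u\in\Delta'$. The normal form of $\pi'(u)$ is obtained from that of $\pi(u)$ as follows. Delete the terms divisible by $y^{bq}$, and take the remainder on division by $E$ with respect to $y$. Then delete the terms divisible by $x^t$. By (\ref{div}) and the freeness of $B^\flat$ over $k[z_{i+1},\ldots,z_m]$, all remaining terms are divisible by $\ell^q$. Divide by $\ell^q$, and delete the terms divisible by $x^s$ or $\ell^s$.

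Only the division by $E$ can raise the degree in $z_m$. It takes fewer than $bq$ steps. Since $i+2<m$, the variable $z_m$ enters $E$ only through $f_m$, so $E$ has degree at most $\delta_{i+1}$ in $z_m$. Hence
$$\deg_m\pi'(u)\leq\deg_m\pi(u)+bq\,\delta_{i+1}=\deg_m\pi(u)+O(\delta_{i+2}),$$
which completes the induction.
\end{proof}

The last multiplication of exponents does not have to be repeated, so a single branch is enough for it. The relation $y=xf$ used below is the one that underlies the example in \cite{Ca}.

\begin{Corollary}\label{system}
For a suitable constant $c_0$, there is a matrix $\Phi$ over $A$, of bounded size $\rho\times\nu$ and with entries of degree $O(\delta)$, such that every generating set of
$$Z:=\{u\in A^\nu\mid\Phi u\equiv0\bmod\ia\}$$
contains a vector with an entry of degree at least $\delta_m-O(\delta_{m-1})$.
\end{Corollary}

\begin{proof}
Take the model given by Proposition \ref{models} for $i=m-2$ and $c=p$. Set
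$$y:=z_{m-2},\qquad x:=z_{m-1}^{\delta_{m-3}},\qquad f:=z_m^{\delta_{m-1}},\qquad q:=\delta_{m-2}.$$
Then $A/J=A^\flat/(y^{pq},x^{pq})$ and $f^q=z_m^{\delta_m}$. The equation
$$\Sigma:\qquad y^qu-x^qv=(y-xf)\,a$$
has available coefficients, and has a solution with $(u,v)=(1,f^q)$. Let $\Gamma$ be the projection of $\Sigma^\sharp$ to $(u,v)$, so that $(\omega,f^q\omega)\in\Gamma$. Let $\Phi$ be a matrix that defines $\Gamma$.

Let $\varepsilon:A/J\to k[z_m]$ be the homomorphism that sends $z_1,\ldots,z_{m-1}$ to $0$. For $(u,v)\in\Gamma$, the element $x^q(f^q\pi(u)-\pi(v))$ vanishes in $A^\flat/(y-xf,x^{pq})$. The ring $A^\flat/(y-xf)$ is free over $k[z_{m-1},z_m]$, so we may cancel $x^q$ modulo $x^{(p-1)q}$. This yields
$$\varepsilon\pi(v)=z_m^{\delta_m}\,\varepsilon\pi(u)\qquad\text{for all }(u,v)\in\Gamma.$$
As $\varepsilon\pi(\omega)=1$, every generating set of $Z$ has a member whose image $(u,v)\in\Gamma$ satisfies $\varepsilon\pi(u)\neq0$. For this member $\deg_m\pi(v)\geq\delta_m$, and Proposition \ref{models} (b) gives the conclusion.
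\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Let $n\geq4$, and let $\Phi=(\Phi_{ij})$ be as in Corollary \ref{system}. Write $\ia=(\zeta_1,\zeta_2)$ with $\zeta_i:=z_i^{c_0\delta}$. The module $\ia^{\rho-1}/\ia^\rho$ is free over $\ol A$, with basis $\zeta_1^{i-1}\zeta_2^{\rho-i}$ for $1\leq i\leq\rho$. Set
$$g_j:=\sum_{i=1}^\rho\zeta_1^{i-1}\zeta_2^{\rho-i}\,\Phi_{ij}\qquad(1\leq j\leq\nu),$$
and let $g_{\nu+1},\ldots,g_{\nu+\rho+1}$ be the monomial generators of $\ia^\rho$. For $u\in A^\nu$, we have $\sum_{j\leq\nu}u_jg_j\in\ia^\rho$ if and only if $u\in Z$. So the module of syzygies of all the $g_j$ projects onto $Z$. The number of the $g_j$ is bounded, and their degrees are at most $c_1\delta$ for some constant $c_1$.

Given a large $d$, let $\delta$ be the largest power of $p$ with $c_1\delta\leq d$. Then $\delta>d/(pc_1)$. Homogenize each $g_j$ to a form of degree $d$ in $R=A[z_0]$, and let $I$ be the ideal generated by these forms. Their syzygies are generated by relations with constant coefficients and by minimal first syzygies of $I$. Setting $z_0=1$ turns these generators into generators of the syzygies of the $g_j$. By Corollary \ref{system}, $I$ has a minimal first syzygy of degree at least
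$$\delta^{F_m}-O(\delta^{F_{m-1}}).$$
This degree is at most $\reg(I)+1$. Since $F_{n-1}=F_m>F_{m-1}$, the theorem follows for large $d$. The remaining values of $d$ are covered by principal ideals, after decreasing $\gamma$.
\end{proof}

\begin{Remark}\label{affine}
The same exponent answers Hermann's problem for a homogeneous linear equation. By Corollary \ref{upperideal} and homogenization, the syzygies of polynomials of degree at most $d$ in $m$ variables are generated by vectors of degree at most $(4d)^{F_m}$. The polynomials $g_j$ above show that, for $m\geq3$, the exponent $F_m$ cannot be lowered in positive characteristic.
\end{Remark}

\begin{Remark}
The characteristic is used in Proposition \ref{models}, in the identity (\ref{frob}) and in the expression of $\alpha_j^q$ and $\beta_j^q$ through $x^q$ and $y^q$. We have no substitute for (\ref{frob}) in characteristic zero.
\end{Remark}

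\section{Ext modules and the homological degree}\label{D}

Let $M$ and $N$ be nonzero finitely generated graded $R$-modules. Following \cite{CHH}, set $r_M:=\reg(M)-\indeg(M)$, and similarly for $N$, and
$$T^i:=\sum_{a-a'=i}\dim_k\Tor_a^R(M,k)\,\dim_k\Tor_{a'}^R(N,k).$$
The next result gives the optimal form, as far as the exponent is concerned, of \cite[Theorem 2.3 (2)]{CHH}. The reduction to cokernels in its proof is taken from there.

\begin{Theorem}\label{ext}
Over any field, for $n\geq2$ and every $i$,
$$\reg(\Ext^i_R(M,N))+i\ \leq\ \bigl[4(r_M+r_N+1)\,T^i\bigr]^{F_{n-1}}+\indeg(N)-\reg(M).$$
In positive characteristic the exponent $F_{n-1}$ cannot be lowered, even for $N=R$, $i=1$ and modules $M$ with bounded Betti numbers.
\end{Theorem}

\begin{proof}
Set $t:=r_M+r_N+1$, $e:=\indeg(N)-\reg(M)-i$ and $\mu:=(4tT^i)^{F_{n-1}}$. Let $(C^\bullet,\partial)$ be the complex of homomorphisms from a minimal free resolution of $M$ to one of $N$. Then $C^i$ is free of rank $T^i$, and we may assume $T^i>0$. For every $j$, the generators of $C^{i+j}$ have degrees between $e-j$ and $e-j+t-1$.

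The maps $\partial^{i-1}$ and $\partial^i$ have rank at most $T^i$. So the modules $(\coker\partial^{i-1})(e)$ and $(\coker\partial^i)(e-1)$ are of type $(T^i,t)$. By Theorem \ref{upper},
$$\reg(\coker\partial^{i-1})\leq e+\mu-1,\qquad\reg(\coker\partial^i)\leq e+\mu-2.$$
The exact sequence
$$0\to\Ext^i_R(M,N)\to\coker\partial^{i-1}\to C^{i+1}\to\coker\partial^i\to0$$
now shows that $\reg(\Ext^i_R(M,N))\leq e+\mu$, as claimed.

For the second assertion, let $I=(g_0,\ldots,g_\nu)$ be an ideal given by Theorem \ref{lower}, with $\nu$ bounded, and define $M$ by
\begin{equation}\label{defM}
0\to R(-d)\xrightarrow{(g_0,\ldots,g_\nu)}R^{\nu+1}\to M\to0.
\end{equation}
Then $r_M=d-1$, $T^1=1$ and $\Ext^1_R(M,R)\cong(R/I)(d)$. The regularity of the last module is at least $\gamma d^{F_{n-1}}-d-1$, which proves the assertion for $n\geq4$. For $n\leq3$, take $I$ generated by two coprime forms of degree $d$, which gives the regularity $d-2$.
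\end{proof}

We now turn to the homological degree. Let $W$ be a finitely generated graded module of dimension $n>0$, and let $K^i(W)$ be the graded dual of its $i$-th local cohomology module. By \cite[Definition 9.4.1]{Va},
$$\hdeg(W)=\deg(W)+\sum_{i=0}^{n-1}\binom{n-1}{i}\hdeg(K^i(W)).$$
We use the inequality
\begin{equation}\label{DGV}
\reg(W)\leq\gen(W)+\hdeg(W)-1
\end{equation}
of \cite[Theorem 2.4]{DGV} and \cite[Theorem 3.1]{Na}. It holds for every nonzero finitely generated graded module $W$, with $\gen(W)$ the largest degree of a minimal generator.

\begin{Theorem}\label{hdeg}
Let $k$ have characteristic $p>0$ and let $n\geq4$. There is a constant $\gamma'>0$ such that, for every large $r$, some standard graded $k$-algebra $\Lambda$ of dimension $n$ and embedding dimension $n+2$ satisfies
$$\reg(\Lambda)\leq r\qquad\text{and}\qquad\hdeg(\Lambda)\geq\gamma'\,r^{F_{n-1}}.$$
\end{Theorem}

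\begin{proof}
Let $I$ and $M$ be as in (\ref{defM}). For large $d$ the ideal $I$ is not principal, so $\nu\geq1$. With two new variables $u$ and $v$, set
$$\Lambda:=R[u,v]\Big/\Bigl((u,v)^{\nu+1}+\Bigl(\sum_{j=0}^\nu g_ju^jv^{\nu-j}\Bigr)\Bigr).$$
As a graded $R$-module,
$$\Lambda\cong M(-\nu)\oplus\bigoplus_{j<\nu}R(-j)^{j+1}.$$
The local cohomology of $\Lambda$ can be computed over $R$. Hence $\dim\Lambda=n$ and $\reg(\Lambda)=d+\nu-1$, and by local duality $K^{n-1}(\Lambda)$ is isomorphic over $R$ to a shift of $R/I$. The definition of the homological degree and (\ref{DGV}) give
$$\hdeg(\Lambda)\geq\hdeg(K^{n-1}(\Lambda))\geq\reg(R/I)+1\geq\gamma\,d^{F_{n-1}}.$$
As $\nu$ is bounded, it suffices to take $d=\lfloor r/2\rfloor$.
\end{proof}

Thus the polynomial bounds of \cite[Section 5]{CHH} cannot be replaced by characteristic-free bounds whose degree grows more slowly than the Fibonacci sequence.

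\end{document}
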